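\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inj}[1]{\lVert #1\rVert_{\mathrm{inj}}}
\newcommand{\op}[1]{\lVert #1\rVert_{\mathrm{op}}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\sos}{\mathrm{SoS}}
\DeclareMathOperator{\rank}{rank}

\title{Sum-of-Squares Bounds for Arbitrary Tensors and\\
Certifying the Spectral Gap of Hypergraphs}
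\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The second eigenvalue of a hypergraph, in the sense of Friedman and Wigderson
(1995), is an injective tensor norm, and no efficient way of computing it is
known. We show that a polynomial separation between the first and second
eigenvalues can nevertheless be certified in polynomial time, in \emph{every}
$r$-uniform hypergraph: the sum-of-squares relaxation of constant degree returns
a number between $\lambda_2$ and $O(n^\eps\sqrt{\lambda_1\lambda_2})$. It follows
that all constraint satisfaction problems on such hypergraphs admit
polynomial-time approximation schemes.

Both results come from a theorem about arbitrary tensors. Up to a factor
$n^\eps$, the sum-of-squares value of a tensor at constant degree is at most its
asymptotic injective norm, the growth rate of the norms of its Kronecker powers.
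The proof interpolates between this norm and the Frobenius norm by means of a
self-improving moment inequality.
\end{abstract}

\section{Introduction}\label{sec:intro}

Can one check efficiently that a hypergraph is an expander? For graphs, an
eigenvalue computation does this, and much of the algorithmic use of spectral
graph theory depends on that fact. The hypergraph eigenvalues of Friedman and
Wigderson~\cite{FW95} give a mixing lemma just as graph eigenvalues do. However,
they are defined through a norm that is NP-hard to compute~\cite{HL13}.

\begin{definition}[Injective norm]
For $T\in(\R^n)^{\otimes r}$, write
$T(x_1,\ldots,x_r)=\ip{T,x_1\otimes\cdots\otimes x_r}$ and
\[
 \inj T=\max_{\norm{x_1}_2=\cdots=\norm{x_r}_2=1}|T(x_1,\ldots,x_r)|\,.
\]
\end{definition}

The adjacency tensor $A$ of an $r$-uniform hypergraph on $[n]$ is the indicator
of the tuples $(a_1,\ldots,a_r)$ that list the vertices of a hyperedge. We write
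$K$ for the adjacency tensor of the complete hypergraph.

\begin{definition}[Eigenvalues of a hypergraph]\label{def:eigen}
Consider an $r$-uniform hypergraph on $[n]$ with $m\ge1$ hyperedges, adjacency
tensor $A$ and density $p=m/\binom nr$. Its first and second eigenvalues are
\[
 \lambda_1=\inj A\,,\qquad \lambda_2=\inj{A-pK}\,,
\]
and its spectral gap is $\lambda_1-\lambda_2$.
\end{definition}

Lucca and Pesenti~\cite{LP26} proved by a union bound that, for $r\ge3$, a random
hypergraph has $\lambda_2=o(\lambda_1)$ once $m\gg n^{r/2}$. Their motivating
question was whether the second eigenvalue of sparse random hypergraphs can be
computed efficiently. More broadly, they suggested that union bounds might be
made to yield efficient algorithms. We address both points without assuming any
randomness.

\subsection{Certifying a spectral gap in arbitrary hypergraphs}

Let $\sos_D(T)$ be the value of the degree-$D$ sum-of-squares relaxation of
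$\inj T$, recalled in Section~\ref{sec:prelims}. It is an upper bound on $\inj T$
that can be computed in polynomial time when $r$ and $D$ are fixed.

\begin{theorem}[Certifying the spectral gap; consequence of
Theorem~\ref{thm:main}]\label{thm:gap}
For all $r\ge2$ and $\eps>0$, there is $D=D(r,\eps)$ such that every $r$-uniform
hypergraph on $n$ vertices satisfies
\[
 \lambda_2\ \le\ \sos_D(A-pK)\ \lesssim_{r,\eps}\ n^\eps\sqrt{\lambda_1\lambda_2}\,.
\]
In particular, for each fixed $c>0$, a polynomial-time algorithm certifies a
spectral gap of $(1-o(1))\lambda_1$ in every hypergraph with
$\lambda_2\le n^{-c}\lambda_1$.
\end{theorem}

The statement has the form of a Cheeger inequality. Up to the factor $n^\eps$, a
computable quantity lies between the expansion parameter $\lambda_2/\lambda_1$
and its square root.

The general-purpose algorithms of~\cite{HLZ10,BGGLT17,HKPT24} approximate the
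injective norm in polynomial time within $n^{(r-2)/2}$, up to logarithms. This
guarantee detects a gap only when $m\ge n^{r-1-o(1)}$, whereas the hypothesis of
Theorem~\ref{thm:gap} can hold with $m=n^{r/2+c}$ for arbitrarily small $c$.
Certificates for sparser hypergraphs have used either
randomness~\cite{AOW15,BM16,dT23} or the expansion of associated
graphs~\cite{AJT19}; see~\cite[Section~5]{AMX26} for both kinds.

Flattening the tensor does not suffice, even for dense hypergraphs. Give the
pairs of vertices independent random signs $f_{ab}$, and include $\{a,b,c,d\}$
with probability $\frac12+\frac16(f_{ab}f_{cd}+f_{ac}f_{bd}+f_{ad}f_{bc})$.
Typically $\lambda_1\asymp n^2$ and $\lambda_2\lesssim n$, while the
$n^2\times n^2$ flattening of $A-pK$ has norm of order $n^2$.

\subsection{Motivation: constraint satisfaction on expanding hypergraphs}

Constraint satisfaction problems on graphs with a small second eigenvalue can be
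solved almost optimally~\cite{BRS11}. We show that the Friedman--Wigderson
eigenvalue has the same consequence. An \emph{instance} with alphabet $[q]$
attaches an arbitrary function $f_S:[q]^S\to[0,1]$ to each hyperedge $S$. The
value of an assignment $\sigma\in[q]^n$ is the average of $f_S(\sigma|_S)$ over
the hyperedges.

\begin{theorem}[Approximation scheme on expanders; see
Section~\ref{sec:csp}]\label{thm:csp}
Fix $r,q\ge2$ and $c,\eps>0$. There is a deterministic polynomial-time algorithm
that, given any instance with alphabet $[q]$ on an $r$-uniform hypergraph with
$\lambda_2\le n^{-c}\lambda_1$, finds an assignment whose value is within $\eps$
of the optimum.
\end{theorem}

The closest earlier result is the approximation scheme of Alev, Jeronimo and
Tulsiani~\cite{AJT19} for high-dimensional expanders and, more generally,
splittable hypergraphs. Their hypothesis concerns the spectra of walks between
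tuples of vertices. It is incomparable with ours: it allows much sparser
hypergraphs, but it controls flattenings, which $\lambda_2$ does not.

\subsection{Sum-of-squares bounds for arbitrary tensors}

The \emph{Kronecker product} $T\boxtimes S$ of two tensors of order $r$ is the
tensor of order $r$ with entries
$(T\boxtimes S)_{(a_1,b_1),\ldots,(a_r,b_r)}=T_{a_1,\ldots,a_r}S_{b_1,\ldots,b_r}$.
Clearly $\inj{T\boxtimes S}\ge\inj T\inj S$. For $r\ge3$ the inequality can be
strict.

\begin{definition}[Asymptotic injective norm]
Let
\[
 \gamma(T)=\lim_{k\to\infty}\inj{T^{\boxtimes k}}^{1/k}
          =\sup_{k\ge1}\inj{T^{\boxtimes k}}^{1/k}\,.
\]
\end{definition}

The two expressions agree by Fekete's lemma, and they are at most the Frobenius
norm of $T$. Our main result is that this quantity bounds the relaxation.

\begin{theorem}[Sum-of-squares is bounded by the asymptotic norm; see
Theorem~\ref{thm:main}]\label{thm:sos}
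For all $r\ge2$ and $\eps>0$, there is $D=D(r,\eps)$ such that every
$T\in(\R^n)^{\otimes r}$ satisfies
\[
 \sos_D(T)\ \lesssim_{r,\eps}\ n^\eps\,\gamma(T)\,.
\]
\end{theorem}

Thus a polynomial integrality gap that survives at all constant degrees has only
one possible source: the injective norm of $T$ fails to be multiplicative under
Kronecker powers.

Neither feature of the bound can be removed. A tensor with independent standard
Gaussian entries has $\inj T\asymp_r\sqrt n$ and $\gamma(T)\asymp_r n^{r/4}$, and
its sum-of-squares value at any constant degree is
$n^{r/4-o(1)}$ or more~\cite{HKPRSS17,PR20}. Also, at each fixed degree, there is a
polynomial gap for the $2\to4$ norm~\cite[Section~1]{HT26}, although the
corresponding tensors satisfy $\gamma(T)=\inj T$.

To apply Theorem~\ref{thm:sos}, we need to estimate $\gamma$. A recent theorem of
Guo, Yao and Zhou, which they report was also found independently by Nilsson,
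shows that two copies suffice.

\begin{theorem}[{\cite[Theorem~1]{GYZ26}, for operators of rank
one}]\label{thm:gyz}
Let $\norm\cdot_{\mathrm{inj},\mathbb C}$ be the injective norm with complex test
vectors. For every tensor $T$ and every $k\ge1$,
\[
 \norm{T^{\boxtimes k}}_{\mathrm{inj},\mathbb C}^2
 \le\norm{T\boxtimes\overline T}_{\mathrm{inj},\mathbb C}^{\,k}\,.
\]
\end{theorem}

The proof of Theorem~\ref{thm:sos} does not use this result. Combining the two
gives the following bound, where $|T|$ is the entrywise absolute value of $T$.

\begin{theorem}[Square-root law; see Corollary~\ref{cor:sqrt}]\label{thm:sqrt}
For all $r\ge2$ and $\eps>0$, there is $D=D(r,\eps)$ such that every
$T\in(\R^n)^{\otimes r}$ satisfies
\[
 \sos_D(T)\ \lesssim_{r,\eps}\ n^\eps\sqrt{\inj T\cdot\inj{\,|T|\,}}\,.
\]
\end{theorem}

In words, sum-of-squares certifies the square root of whatever cancellation the
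signs of $T$ produce. How the cancellation was proved does not matter. In
particular, a union bound on $\inj T$ automatically yields an efficient
certificate. Applied to the bound of~\cite{LP26}, this recovers the exponent
$r/2$ of the best known refutation algorithms; see Example~\ref{ex:random}.

Our results have two limitations. The degree $D$ that we obtain is doubly
exponential in a polynomial of $r/\eps$. Moreover, because of the factor
$n^\eps$, they say nothing when $\lambda_2/\lambda_1$ is merely a small constant.
We leave that case open.

\begin{conjecture}
For all $r\ge3$ and $\delta>0$, there are $\delta'>0$ and $C$ such that every
$r$-uniform hypergraph with $\lambda_2\le\delta'\lambda_1$ satisfies
$\sos_D(A-pK)\le\delta\lambda_1$ for some $D\le C(\log n)^C$.
\end{conjecture}

\subsection{Proof idea: descending from the Frobenius norm}

Let $\pE$ be a pseudo-expectation over unit vectors $x_1,\ldots,x_r$. By
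Cauchy--Schwarz,
\[
 \pE\,T(x_1,\ldots,x_r)\le\norm T_2\,\norm{\pE\,x_1\otimes\cdots\otimes x_r}_2\,.
\]
If the moments of each $x_i$ were as spread out as those of a uniformly random
unit vector, the last factor would be $O(n^{-r/4})$. This would finish the proof,
because testing $T\boxtimes T$ on identity matrices, as in~\cite{HW08}, gives
$n^{-r/4}\norm T_2\le\gamma(T)$.

The difficulty is that a power $x_i^{\otimes k}$ may put unusually large mass on
a subspace of small dimension. We measure this by quantities $[x_i]_{u,k}$, in
which a parameter $u\in[0,1]$ sets the penalty for dimension. We then prove
inequalities of the approximate form
\[
 \pE\,T(x_1,\ldots,x_r)\lesssim\gamma(T)^{1-u}\norm T_2^u\prod_{i=1}^r[x_i]_{u,L}\,,
\]
for all tensors at once. The case $u=1$ follows from Cauchy--Schwarz, and the
case $u=0$ is the theorem. We lower $u$ in small steps, one mode at a time.

A subspace on which $x_\ell^{\otimes k}$ concentrates may be irrelevant to $T$.
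We therefore replace $x_\ell$ by the contraction $g$ of $T$ with the other
vectors, as one does when refuting constraints of odd arity~\cite{AOW15,BM16}.
Concentration of $g$ is always relevant. If $g^{\otimes k}$ has large mass on a
subspace, then its projection is a good test vector for the compression of
$T^{\boxtimes k}$ to that subspace. We apply the inequality from the previous
step to this compression. The dimension of the subspace cancels exactly, leaving
a relation $a_k^2\le B\,a_{kL}$ between the concentration of $g$ at levels $k$ and
$kL$. Iterating this relation turns a crude estimate at a high level into an
almost lossless estimate at level one.

\subsection{Organization of the paper}

Section~\ref{sec:prelims} fixes notation. Section~\ref{sec:main} states the
general inequality, derives Theorems~\ref{thm:gap}, \ref{thm:sos}
and~\ref{thm:sqrt} from it, and then proves it. Section~\ref{sec:ext} records
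approximation ratios that follow, and Section~\ref{sec:csp} proves
Theorem~\ref{thm:csp}. Two standard lemmas are proved in Appendix~\ref{sec:aux}.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Asymptotic notation:} The relation $a\lesssim_s b$ means $a\le Cb$ for
a constant $C$ depending only on $s$, and $a\asymp_s b$ means that it holds in
both directions. Throughout, $R$ is the smallest power of two with $R\ge r$. We
count $1$ as a power of two.

\paragraph{Tensor notation:} We work with tensors
$T\in V_1\otimes\cdots\otimes V_r$, where $V_i$ is a real Euclidean space of
dimension $d_i\ge1$, and we put $d=d_1\cdots d_r$. The Frobenius norm is
$\norm T_2$, and $\circ$ is the entrywise product. The \emph{flattening in mode
$\ell$} is the linear map $F:\bigotimes_{i\ne\ell}V_i\to V_\ell$ defined by
$T(x_1,\ldots,x_r)=\ip{x_\ell,F(\bigotimes_{i\ne\ell}x_i)}$. If $P$ is the
orthogonal projection onto a subspace $U\subseteq V_\ell$, the \emph{compression}
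of $T$ to $U$ is the tensor with flattening $PF$. Its $\ell$-th space is $U$.

\begin{lemma}[Properties of $\gamma$]\label{lem:gamma}
We have $\gamma(T^{\boxtimes k})=\gamma(T)^k$, and compression does not increase
$\gamma$. Moreover,
\begin{equation}\label{eq:frob}
 \norm T_2\le d^{1/4}\gamma(T)\,.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from the definition. The second holds because Kronecker
powers of a compression are compressions of Kronecker powers. For the third,
evaluate $T\boxtimes T$ at the unit vectors
$d_i^{-1/2}\sum_a e_a\otimes e_a\in V_i\otimes V_i$, where $(e_a)$ is an
orthonormal basis. The result is $d^{-1/2}\norm T_2^2$, and it is at most
$\gamma(T)^2$.
\end{proof}

\paragraph{Pseudo-expectations:} A \emph{pseudo-expectation of degree $D$} is a
linear functional $\pE$ on the real polynomials of degree at most $D$ in finitely
many variables, with $\pE1=1$ and $\pE f^2\ge0$ whenever $\deg f\le D/2$. It
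\emph{satisfies} the equation $h=0$ if $\pE[hf]=0$ whenever $\deg(hf)\le D$. For
even $D\ge r$, we define $\sos_D(T)$ as the maximum of $\pE\,T(x_1,\ldots,x_r)$
over pseudo-expectations of degree $D$, in the coordinates of $x_1,\ldots,x_r$,
that satisfy $\norm{x_i}_2^2=1$ for all $i$. This is a semidefinite program of
size $(rn)^{O(D)}$. As usual, we suppress the arbitrarily small numerical error
in solving such programs.

A \emph{polynomial vector} in $V$ is an element of $V$ whose coordinates are
polynomials. Positivity gives the Cauchy--Schwarz inequality
$(\pE\ip{x,y})^2\le\pE\norm x_2^2\cdot\pE\norm y_2^2$ for polynomial vectors of
degree at most $D/2$. It also gives H\"older's inequality
(Lemma~\ref{lem:holder}): for $s\le R$ polynomials of degree at most $D/R$,
\begin{equation}\label{eq:holder}
 \Big|\pE\prod_{i=1}^sf_i\Big|\le\prod_{i=1}^s(\pE f_i^R)^{1/R}\,.
\end{equation}
If $\pE$ and $\pE'$ have degree $D$, then their product $\pE\otimes\pE'$, on
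disjoint sets of variables, is a pseudo-expectation of degree $D$. Indeed, its
moment matrix is a principal submatrix of the Kronecker product of theirs. When
using $\pE\otimes\pE$, we write $x'$ for the copy of $x$ in the second set of
variables.

\section{Pseudo-expectations of arbitrary tensors}\label{sec:main}

We prove Theorem~\ref{thm:sos} in a homogeneous form that allows polynomial test
vectors. Both the induction and the applications need this generality.

\begin{theorem}[Moment inequality]\label{thm:main}
For all $r\ge2$ and $\eps>0$, there are $C\ge1$ and integers $L\ge1$, $D\ge2L$
with the following property. Let $T\in V_1\otimes\cdots\otimes V_r$, let $x_i$ be
a polynomial vector in $V_i$ of degree at most $\Delta$, where $\Delta\ge1$, and
let $\pE$ be a pseudo-expectation of degree at least $D\Delta$. Then
\[
 |\pE\,T(x_1,\ldots,x_r)|\le C\,d^{\,\eps}\,\gamma(T)
 \prod_{i=1}^r\big(\pE\norm{x_i}_2^{2L}\big)^{1/(2L)}\,.
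\]
\end{theorem}

\subsection{Applications of Theorem~\ref{thm:main}}

Theorem~\ref{thm:sos} is immediate. Use $\eps/r$ in place of $\eps$, and note that
the sphere constraints give $\pE\norm{x_i}_2^{2L}=1$.

For the square-root law we need a slicing bound. The argument is the one that
proves multiplicativity for nonnegative tensors~\cite{ZCH10}.

\begin{lemma}\label{lem:slice}
For $T\in(\R^n)^{\otimes r}$ and any tensor $S$ of order $r$, we have
$\inj{T\boxtimes S}\le\inj{\,|T|\,}\inj S$.
\end{lemma}

\begin{proof}
Write the unit test vectors as $X_i=\sum_{a}e_a\otimes X_{i,a}$. Then
\[
 (T\boxtimes S)(X_1,\ldots,X_r)
 =\sum_{a\in[n]^r}T_a\,S(X_{1,a_1},\ldots,X_{r,a_r})
 \le\inj S\sum_{a\in[n]^r}|T_a|\prod_{i=1}^r\norm{X_{i,a_i}}_2\,.
\]
For each $i$, the numbers $\norm{X_{i,a}}_2$ form a unit vector of $\R^n$.
\end{proof}

\begin{corollary}[Square-root law]\label{cor:sqrt}
For all $r\ge2$ and $\eps>0$, there are integers $L\ge1$ and $D\ge2L$ such that,
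for $T\in(\R^n)^{\otimes r}$ and $x_i$, $\pE$ as in Theorem~\ref{thm:main},
\[
 |\pE\,T(x_1,\ldots,x_r)|\lesssim_{r,\eps}n^\eps\sqrt{\inj T\inj{\,|T|\,}}\;
 \prod_{i=1}^r\big(\pE\norm{x_i}_2^{2L}\big)^{1/(2L)}\,.
\]
\end{corollary}

\begin{proof}
A complex unit vector $y+\mathrm iz$ has $\norm y_2+\norm z_2\le\sqrt2$. Hence the
complex injective norm of a real tensor is at most $2^{r/2}$ times its real
injective norm, and Theorem~\ref{thm:gyz} gives
\begin{equation}\label{eq:twocopy}
 \inj{T\boxtimes T}\le\gamma(T)^2\le2^{r/2}\inj{T\boxtimes T}\,.
\end{equation}
Now apply Theorem~\ref{thm:main} with $\eps/r$, and Lemma~\ref{lem:slice} with
$S=T$.
\end{proof}

Specializing to unit vectors gives Theorem~\ref{thm:sqrt}.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
The tensor $pK$ is the average of $A$ over all relabelings of the vertices, so
$\inj{pK}\le\lambda_1$. The injective norm is monotone on nonnegative tensors,
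and $|A-pK|\le A+pK$ entrywise. Thus $\inj{\,|A-pK|\,}\le2\lambda_1$, and the
displayed bound follows from Theorem~\ref{thm:sqrt}.

Constant test vectors and the triangle inequality give
\begin{equation}\label{eq:lambda1}
 r!\,m\,n^{-r/2}\le\lambda_1\le pn^{r/2}+\lambda_2\,.
\end{equation}
The left-hand side is $(1-o(1))pn^{r/2}$. If $\lambda_2\le n^{-c}\lambda_1$, it is
therefore $(1-o(1))\lambda_1$. Take $\eps=c/4$. The computable number
$r!\,m\,n^{-r/2}-\sos_D(A-pK)$ is always a lower bound on the spectral gap, and
under our hypothesis it equals $(1-o(1))\lambda_1$.
\end{proof}

\begin{example}[From a union bound to a certificate]\label{ex:random}
Fix $r\ge3$ and $\delta>0$. Include each hyperedge independently with probability
$p$, where $n^{-r/2}\le p\le n^{-1-\delta}$. The union bound
of~\cite[Section~3]{LP26} shows that $\inj{A-\E A}\lesssim_{r,\delta}1$ with high
probability. On this event, $\inj{\,|A-\E A|\,}\lesssim_{r,\delta}pn^{r/2}$, so
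\[
 \sos_D(A-\E A)\lesssim_{r,\delta,\eps}n^\eps\sqrt{pn^{r/2}}\,.
\]
Bounds of this order underlie the refutation algorithms
of~\cite{AOW15,BM16,dT23}. Those works lose less than $n^\eps$, by analyzing
specially constructed random matrices. Here the only property of $A$ that is
used is the bound on its injective norm. The square root in the estimate of
$\gamma$ is sharp, since~\eqref{eq:frob} gives
$\gamma(A-\E A)\gtrsim_r\sqrt{pn^{r/2}}$ with high probability.
\end{example}

\begin{example}[Tensor completion from a fixed pattern]
Let $A$ be the indicator of a set $\Omega\subseteq[n]^r$ of density $p>0$, and
suppose that $\inj{A-p\mathbf1}\le n^{-c}pn^{r/2}$, where $\mathbf1$ is the
all-ones tensor. We observe on $\Omega$ an unknown tensor $X$ from the convex
hull of the rank-one sign tensors.

Take $D$ from Corollary~\ref{cor:sqrt}. Compute a pseudo-expectation of degree
$2D$ that satisfies $x_{i,a}^2=1$ for all $i,a$, and for which
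$Y=\pE\,x_1\otimes\cdots\otimes x_r$ agrees with $X$ on $\Omega$. One exists,
because $X$ is the moment tensor of a distribution. Each of $X\circ X$,
$X\circ Y$ and $Y\circ Y$ is the moment tensor of the sign vectors
$x_i\circ x_i'$ under a product pseudo-expectation. Since
$\inj{\,|A-p\mathbf1|\,}\le3pn^{r/2}$, the corollary gives
\[
 p\norm{X-Y}_2^2=\ip{p\mathbf1-A,(X-Y)\circ(X-Y)}
 \lesssim_{r,\eps}n^{\eps-c/2}pn^r\,.
\]
So the mean squared error is $O(n^{\eps-c/2})$, for all $X$ simultaneously. This
is the method of Barak and Moitra~\cite{BM16}, who treat random $\Omega$. Harris
and Zhu~\cite{HZ21} treat expanding patterns, with an estimator that is not known
to be efficiently computable.
\end{example}

\subsection{Proof of Theorem~\ref{thm:main}}

We first define the quantities that measure concentration on subspaces.

\begin{definition}[Rank-weighted moments]
Let $x$ be a polynomial vector in $V$, let $u\in[0,1]$, and let $k$ be a power of
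two. If $\pE$ has degree at least $2k\deg x$, put
\[
 [x]_{u,k}=\max_P\left(\frac{\pE\norm{Px^{\otimes k}}_2^2}{(\rank P)^{u/2}}\right)^{1/(2k)},
\]
where $P$ ranges over the nonzero orthogonal projections on $V^{\otimes k}$.
\end{definition}

In particular, $[x]_{0,k}=(\pE\norm x_2^{2k})^{1/(2k)}$.

Fix an integer $N\ge1$ and put $\eta=1/N$. A \emph{stage} is a pair $(u,\ell)$
with $u\in\{0,\eta,\ldots,1-\eta\}$ and $0\le\ell\le r$, or the pair $(1,0)$. The
weights of a stage at level $L$ are
\begin{equation}\label{eq:weights}
 w_i(L)=\begin{cases}
  d_i^{\eta/2}\,[x_i]_{u+\eta,L}&\text{if }i\le\ell,\\[2pt]
  d_i^{\eta/4}\,[x_i]_{u,L}&\text{if }i>\ell.
 \end{cases}
\end{equation}

\begin{definition}\label{def:stage}
The stage $(u,\ell)$ \emph{holds with loss $\delta\ge0$} if there are $C\ge1$, a
power of two $L$, and an integer $D\ge2L$ such that
\begin{equation}\label{eq:stage}
 |\pE\,T(x_1,\ldots,x_r)|\le C\,d^{\,\delta}\,\gamma(T)^{1-u}\norm T_2^u
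 \prod_{i=1}^rw_i(L)
\end{equation}
for all spaces $V_i$, all $T\in V_1\otimes\cdots\otimes V_r$, all $\Delta\ge1$,
all polynomial vectors $x_i$ in $V_i$ of degree at most $\Delta$, and all
pseudo-expectations of degree at least $D\Delta$.
\end{definition}

The constants do not depend on the dimensions, which will let us
apply~\eqref{eq:stage} to Kronecker powers. We use the convention $0^0=1$. The
following three lemmas lead from the stage $(1,0)$ to the stage $(0,0)$.

\begin{lemma}[The Frobenius endpoint]\label{lem:end}
The stage $(1,0)$ holds with loss $0$.
\end{lemma}

\begin{lemma}[Lowering the exponent]\label{lem:lower}
If $(u+\eta,0)$ holds with loss $\delta$, then $(u,r)$ holds with loss $\delta$.
\end{lemma}

\begin{lemma}[Descent in one mode]\label{lem:descent}
Let $\ell\ge1$ and $\theta>0$. If $(u,\ell)$ holds with loss $\delta$, then
$(u,\ell-1)$ holds with loss $\delta+\theta$.
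\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} from
Lemmas~\ref{lem:end}--\ref{lem:descent}]
Take $N=\lceil1/\eps\rceil$ and $\theta=\eta/(2rN)$. The lemmas establish the
stages
\[
 (1,0),\quad(1-\eta,r),\ldots,(1-\eta,0),\quad(1-2\eta,r),\quad\ldots,\quad(0,0)
\]
in this order. Lemma~\ref{lem:descent} is used $rN$ times, so $(0,0)$ holds with
loss $\eta/2$. At that stage, $\prod_iw_i(L)=d^{\eta/4}\prod_i[x_i]_{0,L}$. Since
$3\eta/4\le\eps$, the theorem follows.
\end{proof}

\subsection{Properties of the rank-weighted moments}

Let $\rho_k(x)=\pE\,x^{\otimes k}(x^{\otimes k})^\top$. This matrix is positive
semidefinite; let $\mu_1\ge\mu_2\ge\cdots$ be its eigenvalues. Since
$\pE\norm{Px^{\otimes k}}_2^2=\operatorname{tr}(P\rho_k(x))$, Ky Fan's maximum
principle gives
\begin{equation}\label{eq:kyfan}
 [x]_{u,k}^{2k}=\max_{j\ge1}\frac{\mu_1+\cdots+\mu_j}{j^{u/2}}\,.
\end{equation}
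Appending zero eigenvalues does not change this maximum. So if $x$ takes values
in a subspace of $V$, we may compute $[x]_{u,k}$ in either space.

\begin{lemma}\label{lem:moments}
The following hold whenever the quantities involved are defined.
\begin{enumerate}
\item[(a)] $[x]_{u,k}\le[x]_{0,k}\le(\dim V)^{u/4}[x]_{u,k}$.
\item[(b)] $[Qx]_{u,k}\le[x]_{u,k}$ for every orthogonal projection $Q$ on $V$.
\item[(c)] $[x^{\otimes j}]_{u,k}=[x]_{u,jk}^{\,j}$ for every power of two $j$.
\item[(d)] $[x]_{u,k}\le[x]_{u,2k}$.
\item[(e)] $\norm{\rho_k(x)}_2^2\le(1+k\log\dim V)\,[x]_{1,k}^{4k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use $\rank P\ge1$ for the first inequality and $P=I$ for the second.
For (b), note that $\rho_k(Qx)=Q^{\otimes k}\rho_k(x)Q^{\otimes k}$. By the
min-max principle its $j$-th eigenvalue is at most $\mu_j$,
so~\eqref{eq:kyfan} applies. Part (c) follows from
$\rho_k(x^{\otimes j})=\rho_{jk}(x)$. For (d), the projection $P\otimes P$ has
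rank $(\rank P)^2$, and
\[
 \pE\norm{(P\otimes P)x^{\otimes2k}}_2^2=\pE\norm{Px^{\otimes k}}_2^4
 \ge\big(\pE\norm{Px^{\otimes k}}_2^2\big)^2\,.
\]
For (e), equation~\eqref{eq:kyfan} gives $\mu_j\le j^{-1/2}[x]_{1,k}^{2k}$. Square
this and sum over $j\le(\dim V)^k$.
\end{proof}

\subsection{The Frobenius norm (proof of Lemmas~\ref{lem:end}
and~\ref{lem:lower})}

\begin{proof}[Proof of Lemma~\ref{lem:end}]
Take $L=R/2$ and $D=2R$. With $M=\pE\,x_1\otimes\cdots\otimes x_r$, we have
$|\pE\,T(x_1,\ldots,x_r)|\le\norm T_2\norm M_2$. Applying~\eqref{eq:holder} to
$\pE\otimes\pE$ gives
\[
 \norm M_2^2=(\pE\otimes\pE)\prod_{i=1}^r\ip{x_i,x_i'}
 \le\prod_{i=1}^r\Big((\pE\otimes\pE)\ip{x_i,x_i'}^R\Big)^{1/R}
 =\prod_{i=1}^r\norm{\rho_L(x_i)}_2^{2/R}\,.
\]
By Lemma~\ref{lem:moments}(e),
\[
 \norm M_2\le\prod_{i=1}^r(1+L\log d_i)^{1/(2R)}[x_i]_{1,L}
 \lesssim_{r,\eta}\prod_{i=1}^rd_i^{\eta/4}[x_i]_{1,L}\,.\qedhere
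\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
By~\eqref{eq:frob}, $\norm T_2^\eta\le\gamma(T)^\eta\prod_id_i^{\eta/4}$. Hence
\[
 \gamma(T)^{1-u-\eta}\norm T_2^{u+\eta}\prod_{i=1}^rd_i^{\eta/4}[x_i]_{u+\eta,L}
 \le\gamma(T)^{1-u}\norm T_2^{u}\prod_{i=1}^rd_i^{\eta/2}[x_i]_{u+\eta,L}\,.
\]
So the inequality of the stage $(u+\eta,0)$ implies that of the stage $(u,r)$.
\end{proof}

\subsection{Self-improvement (proof of Lemma~\ref{lem:descent})}

Suppose that $(u,\ell)$ holds with loss $\delta$ and constants $C,L,D$. Choose an
integer $J\ge1$ with $2^{-J}\le\theta$, and put
\begin{equation}\label{eq:newconstants}
 v=u+\eta\,,\qquad L'=RL^J\,,\qquad D'=2L'D\,.
\end{equation}
Let the $x_i$ have degree at most $\Delta$, and let $\pE$ have degree at least
$D'\Delta$. Let $F$ be the flattening of $T$ in mode $\ell$, and define
\[
 g=F\Big(\bigotimes_{i\ne\ell}x_i\Big)\,,\qquad W=\prod_{i\ne\ell}w_i(L')\,.
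\]
The weights with $i\ne\ell$ are the same at the stages $(u,\ell)$ and
$(u,\ell-1)$, so $W$ is unambiguous. The vector $g$ has degree at most $R\Delta$,
so its rank-weighted moments are defined up to level $L^J$.

\begin{lemma}[Bounding the contraction]\label{lem:contraction}
In this setting,
\[
 [g]_{v,1}\le C\,d^{\,\delta+\theta/2}\,\gamma(T)^{1-u}\op F^u\,W\,.
\]
\end{lemma}

\begin{proof}
Write $a_k=[g]_{v,k}$ and $B=C\,d^{\,\delta}\gamma(T)^{1-u}\op F^uW$. We first
show that
\begin{equation}\label{eq:self}
 a_k^2\le B\,a_{kL}\qquad\text{for }k\in\{1,L,\ldots,L^{J-1}\}\,.
\end{equation}
Let $P$ attain the maximum defining $a_k$, and let $s=\rank P$. Let $T'$ be the
compression of $T^{\boxtimes k}$ to the range of $P$ in mode $\ell$. Up to the
order of the tensor factors in its domain, the flattening of $T'$ is
$PF^{\otimes k}$, which has rank at most $s$. Together with
Lemma~\ref{lem:gamma}, this gives
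\[
 \norm{T'}_2\le s^{1/2}\op F^k\,,\qquad\gamma(T')\le\gamma(T)^k\,.
\]
The dimensions of $T'$ are $s$ in mode $\ell$ and $d_i^k$ in mode $i\ne\ell$.
Their product is at most $d^k$.

We test $T'$ on the vectors $y_\ell=Pg^{\otimes k}$ and $y_i=x_i^{\otimes k}$ for
$i\ne\ell$. The value is
\[
 \pE\,T'(y_1,\ldots,y_r)=\pE\norm{Pg^{\otimes k}}_2^2=s^{v/2}a_k^{2k}\,.
\]
These vectors have degree at most $kR\Delta$, and $DkR\Delta\le D'\Delta$. So we
may apply the inequality~\eqref{eq:stage} of the stage $(u,\ell)$ to $T'$ and
$y_1,\ldots,y_r$. By Lemma~\ref{lem:moments}(b),(c), the weight of mode $\ell$ in
this application is
\[
 s^{\eta/2}[Pg^{\otimes k}]_{v,L}\le s^{\eta/2}a_{kL}^k\,.
\]
By Lemma~\ref{lem:moments}(c),(d), the weight of mode $i\ne\ell$ is
$w_i(kL)^k\le w_i(L')^k$. Therefore
\[
 s^{v/2}a_k^{2k}\le C\,d^{\,k\delta}\,\gamma(T)^{k(1-u)}\cdot
 s^{u/2}\op F^{ku}\cdot s^{\eta/2}a_{kL}^k\cdot W^k\,.
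\]
The powers of $s$ cancel because $v=u+\eta$. Taking $k$-th roots and using
$C\ge1$ proves~\eqref{eq:self}.

Next we bound $a_k$ crudely at the top level $k=L^J$. Put
$z=(\bigotimes_{i\ne\ell}x_i)^{\otimes k}$. The polynomial
$\op F^{2k}\norm z_2^2-\norm{F^{\otimes k}z}_2^2$ is a sum of squares. Using this
and then~\eqref{eq:holder}, we get
\[
 a_k^{2k}\le\pE\norm g_2^{2k}
 \le\op F^{2k}\;\pE\prod_{i\ne\ell}\norm{x_i}_2^{2k}
 \le\op F^{2k}\prod_{i\ne\ell}[x_i]_{0,L'}^{2k}\,.
\]
Lemma~\ref{lem:moments}(a) gives $[x_i]_{0,L'}\le d_i^{1/4}w_i(L')$, so
$a_{L^J}\le d^{1/4}\op FW$. Moreover,
$\op F\le\norm T_2\le d^{1/4}\gamma(T)$ by~\eqref{eq:frob}, and thus
$\op F\le d^{1/4}\gamma(T)^{1-u}\op F^u$. It follows that
\begin{equation}\label{eq:crude}
 a_{L^J}\le d^{1/2}B\,.
\end{equation}
Finally, applying~\eqref{eq:self} $J$ times and then~\eqref{eq:crude} yields
\[
 a_1\le B^{1-2^{-J}}\,(a_{L^J})^{2^{-J}}\le d^{\,2^{-J-1}}B\le d^{\,\theta/2}B\,.
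 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:descent}]
By Cauchy--Schwarz and Lemma~\ref{lem:moments}(a),(d),
\[
 |\pE\,T(x_1,\ldots,x_r)|=|\pE\ip{x_\ell,g}|\le[x_\ell]_{0,1}\,[g]_{0,1}
 \le d_\ell^{u/4}[x_\ell]_{u,L'}\cdot d_\ell^{v/4}[g]_{v,1}\,.
\]
Since $u/4+v/4=u/2+\eta/4$, Lemma~\ref{lem:contraction} gives
\begin{equation}\label{eq:almost}
 |\pE\,T(x_1,\ldots,x_r)|\le C\,d^{\,\delta+\theta/2}\,\gamma(T)^{1-u}
 \big(\sqrt{d_\ell}\,\op F\big)^u\cdot d_\ell^{\eta/4}[x_\ell]_{u,L'}\cdot W\,.
\end{equation}
This holds for every tensor. It is the inequality of the stage $(u,\ell-1)$,
except that $\sqrt{d_\ell}\,\op F$ appears in place of $\norm T_2$. We correct
this by splitting the spectrum of $F$.

Assume $T\ne0$, and put $\tau=\norm T_2^2/d_\ell$. Let $U_0\subseteq V_\ell$ be
spanned by the eigenvectors of $FF^\top$ with eigenvalue at most $\tau$. For
$1\le j\le\lceil\log_2d_\ell\rceil$, let $U_j$ be spanned by those with
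eigenvalue in $(2^{j-1}\tau,2^j\tau]$. Since
$\operatorname{tr}FF^\top=\norm T_2^2$, these subspaces form an orthogonal
decomposition of $V_\ell$, and the projections $Q_j$ onto them satisfy
\[
 \dim U_j\cdot\op{Q_jF}^2\le2\norm T_2^2\,.
\]
For each nonzero $U_j$, let $T_j$ be the compression of $T$ to $U_j$. Then
\[
 T(x_1,\ldots,x_r)=\sum_jT_j(x_1,\ldots,Q_jx_\ell,\ldots,x_r)\,.
\]
Apply~\eqref{eq:almost} to each term. We have $\dim U_j\le d_\ell$,
$\gamma(T_j)\le\gamma(T)$ and $[Q_jx_\ell]_{u,L'}\le[x_\ell]_{u,L'}$, and $W$ is
unchanged. Hence
\[
 |\pE\,T(x_1,\ldots,x_r)|\le\sqrt2\,C\,(2+\log_2d)\,d^{\,\delta+\theta/2}\,
 \gamma(T)^{1-u}\norm T_2^u\cdot d_\ell^{\eta/4}[x_\ell]_{u,L'}\cdot W\,.
\]
As $2+\log_2d\lesssim_\theta d^{\,\theta/2}$, the stage $(u,\ell-1)$ holds with
loss $\delta+\theta$, at level $L'$ and with degree parameter $D'$.
\end{proof}

\begin{remark}[Size of the degree]
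The proof of Theorem~\ref{thm:main} applies the update~\eqref{eq:newconstants} a
total of $rN$ times, with $J=O(\log(rN))$. Thus
$\log D\le(O(\log(rN)))^{rN}$, where $N=\lceil1/\eps\rceil$.
\end{remark}

\section{Extensions to approximation ratios}\label{sec:ext}

Any comparison between $\gamma(T)$ and $\inj T$ turns Theorem~\ref{thm:sos} into
an approximation guarantee. We record some by-products of this kind. They concern
the value of the norm; the algorithms do not produce test vectors.

\begin{corollary}\label{cor:ratios}
Fix $r\ge2$ and $\eps>0$. In polynomial time, one can approximate
\begin{enumerate}
\item[(a)] $\gamma(T)$ within $O(n^\eps)$, for every $T\in(\R^n)^{\otimes r}$;
\item[(b)] $\inj T$ within $O(n^{(r-2)/4+\eps})$, for every
$T\in(\R^n)^{\otimes r}$;
\item[(c)] $\inj T$ within $O(n^\eps)$, if $T$ has nonnegative entries;
\item[(d)] $\norm G_{2\to r}=\max_{\norm x_2=1}\norm{Gx}_r$ within $O(n^\eps)$, if
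$r$ is even and $G$ is a matrix with $n$ columns.
\end{enumerate}
\end{corollary}

For comparison, the exponents in~\cite{BGGLT17} are $(r-2)/2$ for (b) and
$(r-2)/4$ for (c), and the exponent in~\cite{HT26} for (d) is
$\frac14-\frac1{2r}$.

\begin{proof}
(a) By Theorem~\ref{thm:sos}, Lemma~\ref{lem:gamma} and~\eqref{eq:twocopy},
\[
 2^{-r/2}\gamma(T)^2\le\sos_D(T\boxtimes T)\lesssim_{r,\eps}n^{2\eps}\gamma(T)^2\,.
\]

(b) Let $F$ be the flattening in mode $1$. For a unit vector $x$,
\[
 \norm{F^\top x}_2^2=\sum_{b_3,\ldots,b_r}
 \norm{T(x,\cdot,e_{b_3},\ldots,e_{b_r})}_2^2\le n^{r-2}\inj T^2\,.
\]
Given unit vectors $X_i=\sum_bX_{i,b}\otimes e_b$, factor
$F\otimes F=(I\otimes F)(F\otimes I)$ to get
\[
 \norm{(F\otimes F)(X_2\otimes\cdots\otimes X_r)}_2^2
 \le\op F^2\sum_{b_2,\ldots,b_r}
 \norm{F(X_{2,b_2}\otimes\cdots\otimes X_{r,b_r})}_2^2\le\op F^2\inj T^2\,.
\]
Hence $\inj{T\boxtimes T}\le n^{(r-2)/2}\inj T^2$, and~\eqref{eq:twocopy} gives
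$\gamma(T)\lesssim_rn^{(r-2)/4}\inj T$.

(c) Lemma~\ref{lem:slice} and induction on $k$ give $\gamma(T)=\inj T$.

(d) Let $T=\sum_jg_j^{\otimes r}$, where the $g_j$ are the rows of $G$. By
H\"older's inequality, $\inj T=\norm G_{2\to r}^r$. If $X$ is a matrix with
columns $X_b$ and $\norm X_2=1$, the triangle inequality in $\ell_{r/2}$ gives
\[
 \Big(\sum_j\norm{X^\top g_j}_2^r\Big)^{2/r}\le\sum_b\norm{GX_b}_r^2
 \le\norm G_{2\to r}^2\,.
\]
So for every tensor $S$ and all unit test vectors $X_i$, viewed as matrices,
\[
 (T\boxtimes S)(X_1,\ldots,X_r)\le\inj S\sum_j\prod_i\norm{X_i^\top g_j}_2
 \le\inj S\inj T\,.
\]
Again $\gamma(T)=\inj T$ by induction.
\end{proof}

\section{Constraint satisfaction on hypergraphs with a spectral gap}
\label{sec:csp}

We prove Theorem~\ref{thm:csp} by global correlation rounding~\cite{BRS11,RT12}.
That method needs an inequality which bounds correlations on hyperedges by
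correlations on uniformly random tuples. For graphs, the inequality comes from
applying the eigenvalue bound to two independent copies of the solution.
Corollary~\ref{cor:sqrt} lets us do the same for hypergraphs.

In this section, $\lambda_2\le n^{-c}\lambda_1$, and $L,D$ are the constants of
Corollary~\ref{cor:sqrt} for the exponent $c/4$. Small instances can be solved by
enumeration, so we take $n$ large. Then $r!\,m\ge pn^r/2$,
and~\eqref{eq:lambda1} gives $\lambda_1\le2pn^{r/2}$.

\begin{lemma}[Local to global]\label{lem:localglobal}
Let $\pE$ have degree at least $2D$, and let $x_1,\ldots,x_r$ be polynomial
vectors in $\R^n$ of degree at most $1$. Suppose that
$\pE\,x_{i,a_1}^2\cdots x_{i,a_L}^2\le1$ for all $i$ and all
$a_1,\ldots,a_L\in[n]$. Then $M=\pE\,x_1\otimes\cdots\otimes x_r$ satisfies
\[
 \frac{\ip{A,M\circ M}}{r!\,m}\lesssim_{r,c}\frac{\norm M_2^2}{n^r}+n^{-c/4}\,.
\]
\end{lemma}

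\begin{proof}
We have $M\circ M=(\pE\otimes\pE)\bigotimes_i(x_i\circ x_i')$. The vectors
$x_i\circ x_i'$ have degree at most $2$, and
\[
 (\pE\otimes\pE)\norm{x_i\circ x_i'}_2^{2L}
 =\sum_{a_1,\ldots,a_L}\big(\pE\,x_{i,a_1}^2\cdots x_{i,a_L}^2\big)^2\le n^L\,.
\]
Recall that $\inj{\,|A-pK|\,}\le2\lambda_1$. By Corollary~\ref{cor:sqrt},
\[
 |\ip{A-pK,M\circ M}|\lesssim_{r,c}n^{c/4}\sqrt{\lambda_1\lambda_2}\;n^{r/2}
 \le2n^{-c/4}pn^r\,.
\]
Add $p\ip{K,M\circ M}\le p\norm M_2^2$ and divide by $r!\,m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
Introduce a variable $y_{s,a}$ for the event $\sigma_a=s$, with the equations
$y_{s,a}^2=y_{s,a}$, $y_{s,a}y_{s',a}=0$ for $s\ne s'$, and $\sum_sy_{s,a}=1$.
The value of an assignment is a polynomial of degree $r$ in these variables. For
a constant $t$ chosen below, maximize its pseudo-expectation over all $\pE$ of
degree $2(t+D+r)$ that satisfy the equations. The maximum is at least the optimum
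of the instance.

Such a functional defines consistent probability distributions on the
assignments to any $t+D+r$ vertices. Let $\omega$ be an assignment to at most $t$
vertices that has positive probability, and let $\mathbf1_\omega$ be its
indicator monomial. Then $\pE_\omega f=\pE[\mathbf1_\omega^2f]/\pE\mathbf1_\omega^2$
is a pseudo-expectation of degree $2(D+r)$ satisfying the same equations. Write
\[
 y_s=(y_{s,a})_{a\in[n]}\,,\qquad\bar y_s=\pE_\omega y_s\,,\qquad
 z_s=y_s-\bar y_s\,,\qquad\Sigma_s=\pE_\omega z_sz_s^\top\,.
\]
By Lemma~\ref{lem:condition}, there is a distribution over $\omega$ under which
$\pE_\omega$ averages to $\pE$ and
\begin{equation}\label{eq:global}
 \E_\omega\norm{\Sigma_s}_2\le n\sqrt{(\log q)/t}\qquad\text{for all }s\in[q]\,.
\end{equation}

Given $\omega$, assign the vertices independently, giving $a$ the value $s$ with
probability $\bar y_{s,a}$. For $\mathbf s\in[q]^r$, telescoping gives
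\[
 \pE_\omega\bigotimes_{i=1}^ry_{s_i}-\bigotimes_{i=1}^r\bar y_{s_i}
 =\sum_{i=1}^rM^{\mathbf s,i}\,,\qquad
 M^{\mathbf s,i}=\pE_\omega\Big[\bigotimes_{j<i}\bar y_{s_j}\otimes z_{s_i}
 \otimes\bigotimes_{j>i}y_{s_j}\Big]\,.
\]
The payoffs lie in $[0,1]$. So the expected value of this assignment differs from
the value under $\pE_\omega$ by at most
\begin{equation}\label{eq:error}
 \sum_{\mathbf s,i}\frac{\ip{A,|M^{\mathbf s,i}|}}{r!\,m}
 \le\sum_{\mathbf s,i}
 \left(\frac{\ip{A,M^{\mathbf s,i}\circ M^{\mathbf s,i}}}{r!\,m}\right)^{1/2}.
\end{equation}

The $a$-th coordinate of each of $y_s$, $\bar y_s$ and $z_s$ is a function of
$\sigma_a$ with values in $[-1,1]$. Since $\pE_\omega$ agrees with a probability
distribution on any $D+r$ vertices, Lemma~\ref{lem:localglobal} applies to
$M^{\mathbf s,i}$. For the same reason, each of the $n^{r-1}$ fibers of
$M^{\mathbf s,i}$ in mode $i$ has the form $\pE_\omega[z_{s_i}f]$ with
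$\pE_\omega f^2\le1$. By Cauchy--Schwarz, such a fiber has squared norm at most
$\op{\Sigma_{s_i}}$. Thus
$\norm{M^{\mathbf s,i}}_2^2\le n^{r-1}\norm{\Sigma_{s_i}}_2$.

By Lemma~\ref{lem:localglobal}, \eqref{eq:global} and Jensen's inequality, the
average of~\eqref{eq:error} over $\omega$ is
\[
 \lesssim_{r,c}q^r\left(\Big(\frac{\log q}t\Big)^{1/4}+n^{-c/8}\right).
\]
This is at most $\eps/2$ when $t$ and $n$ are large enough in terms of
$r,q,c,\eps$. So for some $\omega$, independent rounding has expected value
within $\eps/2$ of the optimum. The algorithm tries all of the polynomially many
$\omega$, derandomizes each rounding by the method of conditional expectations,
and returns the best assignment found.
\end{proof}

\appendix
\section{Auxiliary lemmas}\label{sec:aux}

\begin{lemma}\label{lem:holder}
Let $k\ge2$ be a power of two, let $\pE$ have degree $D$, and let
$f_1,\ldots,f_s$ be polynomials of degree at most $D/k$, where $s\le k$. Then
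$|\pE\prod_if_i|\le\prod_i(\pE f_i^k)^{1/k}$.
\end{lemma}

\begin{proof}
After appending factors equal to $1$, we may assume $s=k$. The case $k=2$ is
Cauchy--Schwarz. For larger $k$, Cauchy--Schwarz gives
\[
 \Big(\pE\prod_{i\le k}f_i\Big)^2\le\pE\prod_{i\le k/2}f_i^2\cdot
 \pE\prod_{i>k/2}f_i^2\,.
\]
Apply the case $k/2$ to the polynomials $f_i^2$ in each factor.
\end{proof}

\begin{lemma}[Conditioning~\cite{BRS11,RT12}]\label{lem:condition}
In the setting of the proof of Theorem~\ref{thm:csp}, there is $0\le j<t$ with the
following property. Choose $a_1,\ldots,a_j\in[n]$ independently and uniformly,
and draw $\omega$ from the local distribution on these vertices. Then
$\pE_\omega$ averages to $\pE$, and~\eqref{eq:global} holds.
\end{lemma}

\begin{proof}
The first assertion holds for every $j$, because the indicators
$\mathbf1_\omega$ on a fixed set of vertices sum to $1$. Those of probability
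zero contribute nothing, by Cauchy--Schwarz.

Let $h_j$ be the average of the conditional entropy
$H(\sigma_a\mid\sigma_{a_1},\ldots,\sigma_{a_j})$ over independent uniform
vertices $a,a_1,\ldots,a_j$. Since $0\le h_t\le h_0\le\log q$, some $j<t$
satisfies
\[
 \E_{a,b,a_1,\ldots,a_j}\,I(\sigma_a;\sigma_b\mid\sigma_{a_1},\ldots,\sigma_{a_j})
 =h_j-h_{j+1}\le\frac{\log q}t\,.
\]
Given $\omega$, the number $|(\Sigma_s)_{ab}|$ is at most the total variation
distance between the law of $(\sigma_a,\sigma_b)$ and the product of its
marginals. By Pinsker's inequality, its square is at most the mutual information
of $\sigma_a$ and $\sigma_b$ given $\omega$. Summing over $a,b$ gives
$\E_\omega\norm{\Sigma_s}_2^2\le n^2(\log q)/t$, and~\eqref{eq:global} follows
from Jensen's inequality.
\end{proof}

\end{document}
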